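\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\mathsf d}
\newcommand{\vv}{\mathsf v}
\newcommand{\HH}{\mathbf H}
\newcommand{\DD}{\mathbb D}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Comm}{Comm}
\DeclareMathOperator{\loss}{loss}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Simplicity and disjointness of length spectra]{Simplicity and disjointness of length spectra with applications to correlations}
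\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Ga<\PSL_2(\C)$ be convex cocompact, for instance the group of a closed hyperbolic surface, and suppose that some element has transcendental trace. This excludes only countably many groups up to conjugacy. We prove that, outside an exponentially small proportion, a closed geodesic is determined by its complex length up to orientation and the action of the commensurator. Hence the number of \emph{distinct} lengths up to $T$ is asymptotic to an explicit rational multiple of $e^{\delta_\Ga T}/(\delta_\Ga T)$. We also prove that two such groups are either commensurable or share only an exponentially small part of their combined spectra.

Both results follow from one theorem, which also applies in tubes and gives versions without multiplicity of the counting theorems of Chow and Oh. The proof deforms $\Ga$ along an algebraic curve and recovers a typical word from the zeros of its trace, by Anderson localization.
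\end{abstract}

\maketitle

\section{Introduction}

Let $\Ga<\PSL_2(\C)$ be a convex cocompact subgroup, always assumed torsion-free and non-elementary. Groups of closed hyperbolic surfaces, quasi-Fuchsian groups and Schottky groups are examples. A non-trivial conjugacy class $[\ga]\in[\Ga]$ has a length $\ell_\ga$ and a holonomy. Together they form the complex length $\ell^\C_\ga\in\C/2\pi i\Z$, given by $\tr^2\ga=4\cosh^2(\ell_\ga^\C/2)$. For Fuchsian groups $\ell_\ga^\C=\ell_\ga$. If $\delta_\Ga$ is the critical exponent, the prime geodesic theorem (see \cite{Rob}) reads
\begin{equation}\label{pgt}
\#\{[\ga]\in[\Ga]:\ell_\ga\le T\}\sim\frac{e^{\delta_\Ga T}}{\delta_\Ga T}.
\end{equation}
Extending work of Schwartz-Sharp \cite{SS}, Chow-Oh \cite{CO} proved a joint version for a tuple $\rho=(\rho_1,\dots,\rho_r)$ of faithful Zariski dense convex cocompact representations in rank one groups. For $\vv=(v_1,\dots,v_r)$ in the interior of the spectrum cone and $\e_i>0$,
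\begin{equation}\label{co}
\#\{[\ga]: v_iT\le\ell_{\rho_i(\ga)}\le v_iT+\e_i,\ 1\le i\le r\}\sim c\,\frac{e^{\delta_\rho(\vv)T}}{T^{(r+1)/2}}.
\end{equation}

These formulas count geodesics rather than lengths, and \eqref{co} compares spectra through a marking. We ask how many different numbers occur in a length spectrum, and how many of them can occur in the spectrum of another group.

\subsection*{Coincidences of lengths}
Equal lengths cannot be avoided. By the trace identities of Horowitz \cite{Hor}, multiplicities are unbounded on every closed hyperbolic surface \cite{Ran}. On arithmetic surfaces their mean grows exponentially \cite{LS}, and the same happens on some non-arithmetic surfaces defined over number fields \cite{BCDT}.

Call $\Ga$ \emph{transcendental} if some element has transcendental trace. All but countably many conjugacy classes of convex cocompact groups are transcendental. Our main result says that for these groups almost every coincidence of lengths comes from a common finite cover.

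\begin{theorem}\label{main}
Let $\Ga_1,\Ga_2<\PSL_2(\C)$ be convex cocompact, with $\Ga_1$ transcendental and $\delta_{\Ga_1}\ge\delta_{\Ga_2}$. There exists $\eta>0$ such that all but $O(e^{(\delta_{\Ga_1}-\eta)T})$ of the classes $[\ga_1]\in[\Ga_1]$ with $\ell_{\ga_1}\le T$ have the following property. If $\ga_2\in\Ga_2$ and $\ell^\C_{\ga_2}=\ell^\C_{\ga_1}$, then
$$\ga_2=g\ga_1^{\pm1}g^{-1}$$
for some $g\in\PSL_2(\C)$ such that $g\Ga_1g^{-1}$ and $\Ga_2$ are commensurable.
\end{theorem}

The case $\Ga_1=\Ga_2$ gives a prime geodesic theorem without multiplicities. Let $\Comm(\Ga)$ be the commensurator of $\Ga$ in $\PSL_2(\C)$. It contains a transcendental $\Ga$ with finite index (see Section \ref{sec:app}).

\begin{corollary}[Simplicity]\label{simple}
If $\Ga$ is transcendental, then as $T\to\infty$,
$$\#\{\ell^\C_\ga:\ga\in\Ga,\ \ell_\ga\le T\}\sim\frac{p_\Ga}2\cdot\frac{e^{\delta_\Ga T}}{\delta_\Ga T},$$
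where $p_\Ga$ is the proportion of elements with a fixed point in the permutation group induced by $\Comm(\Ga)$ on $\Comm(\Ga)/\Ga$.
\end{corollary}

\subsection*{Unmarked correlations}
Let $m_\Ga(z)$ be the number of classes in $[\Ga]$ of complex length $z$. We say that $\Ga_1,\Ga_2$ form a \emph{Sunada pair} if, after a conjugation, they are finite index subgroups of one discrete group and have the same permutation character \cite{Sun}.

\begin{corollary}[Disjointness]\label{disjoint}
Let $\Ga_1,\Ga_2$ be convex cocompact, at least one of them transcendental, and put $\delta=\max_i\delta_{\Ga_i}$.
\begin{enumerate}
\item If no conjugate of $\Ga_1$ is commensurable with $\Ga_2$, then for some $\eta>0$ the two groups share only $O(e^{(\delta-\eta)T})$ complex lengths of real part at most $T$.
\item If $\sum_{\operatorname{Re}z\le T}|m_{\Ga_1}(z)-m_{\Ga_2}(z)|=o(e^{\delta T}/T)$, then $\Ga_1,\Ga_2$ form a Sunada pair.
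\end{enumerate}
\end{corollary}

\begin{remark}
(1) The closest earlier result on distinct lengths that we know is due to Hao \cite{Hao}. It gives the growth rate $e^{(1-\e)T}$ on a subset of moduli space of positive Weil-Petersson volume, in genus at least three. The conjectures of Sarnak and Schmutz concern the much smaller rate $e^{T/2}$; see \cite{Bog} for recent progress. Basmajian-Parlier \cite{BP} proved an analogue of Corollary \ref{simple} for topological types of geodesics.

(2) Reid asked whether hyperbolic manifolds with the same length spectrum are commensurable, and proved this for arithmetic surfaces \cite{Re1,Re2}. Wolpert \cite{Wol} showed that a generic surface is determined by its spectrum. See also \cite{Pes,FM,KM}. Corollary \ref{disjoint} answers Reid's question for every transcendental surface, and it only needs the two spectra to overlap in a proportion $e^{-o(T)}$.

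(3) Transcendence cannot be dropped, in view of the examples above and those of Vign\'eras \cite{Vig}. We prove nothing about groups with algebraic traces, which include the groups of all closed hyperbolic $3$-manifolds.
\end{remark}

\subsection*{Jordan projections in tubes}
The classes in \eqref{co} are usually exponentially rare for each single $\rho_i$, so Theorem \ref{main} says nothing about them. We prove a more general statement, Theorem \ref{gen}, which applies in every interior direction of a limit cone. It gives the following.

\begin{theorem}\label{tubes}
\begin{enumerate}
\item In \eqref{co}, suppose that $\rho_1(\Ga)<\PSL_2(\R)$ is transcendental. Then the number of distinct vectors $(\ell_{\rho_1(\ga)},\dots,\ell_{\rho_r(\ga)})$ in the box is comparable to the right-hand side of \eqref{co}. It is asymptotic to half of it if $\rho_1(\Ga)$ is its own commensurator.
\item Consider the Hitchin component of a closed surface of genus at least three in $\PSL_N(\R)$, $N\ge3$. For every Zariski dense $\rho$ outside a countable union of proper analytic subsets, and every essential tube in the sense of \cite{CO}, the number of distinct Jordan projections of norm at most $T$ in the tube is asymptotic to their number with multiplicity, which is given by \cite[Theorem 1.4]{CO}.
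\end{enumerate}
\end{theorem}

\subsection*{On the proofs}
A transcendental trace lets us deform $\Ga_1$ and $\Ga_2$ along an algebraic curve on which every equality $\tr X=\pm\tr Y$ persists. We follow the curve to a parameter $t_*$ at which $\Ga_1$ is still discrete but bifurcates. For a typical word $X$, the function $t\mapsto\tr X_t$ has zeros near $t_*$. These behave like eigenvalues of a random Schr\"odinger operator on a circle: each is caused by a cancellation at one place in the cyclic word.

Using discreteness at $t_*$, we show that such a zero, together with the letters on one side of its place, essentially determines the letters on the other side. A zero of $\tr X$ is also a zero of $\tr Y$, so it has a place in $Y$ as well. An entropy argument then finds three subwords of $X$ which can be varied independently, each affecting a different third of $Y$. The identity $\tr X=\pm\tr Y$ becomes trilinear, and linear algebra gives one matrix $g$ carrying many elements of $\Ga_1$ into $\Ga_2$. To see that $g$ commensurates, we use self-joinings in $\PSL_2(\C)^2$ and the fact that their spectrum cones have interior.

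Several ideas are borrowed. The link between bifurcations, Lyapunov exponents and zeros of traces is due to Deroin-Dujardin \cite{DD}; Proposition \ref{bif} is a version of their theorem for the measures needed here. Proposition \ref{loc} adapts the elimination of double resonances \cite{BG,JZ} and the avalanche principle \cite{GS}. Gorodetski-Kleptsyn \cite{GK} describe similar cancellations for monotone real families. Lemma \ref{tri} is the classical description of the symmetries of matrix multiplication \cite{dG}.

\subsection*{Organization}
\begin{itemize}
\item Section \ref{sec:pre} states the general theorem and constructs the curve.
\item Section \ref{sec:ld} treats large deviations and the Lyapunov exponent.
\item Sections \ref{sec:loc} and \ref{sec:dec} localize the zeros of a trace and recover the word from them.
\item Section \ref{sec:proof} reduces the general theorem to Proposition \ref{iso}, which is proved in Section \ref{sec:iso}.
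\item Section \ref{sec:app} deduces the results stated above.
\end{itemize}

\section{Preliminaries}\label{sec:pre}

Matrices carry the operator norm, and $x\wedge y$ is the determinant of $x,y\in\C^2$. For $A\in\SL_2(\C)$, choose unit vectors $u=u(A)$ and $w=w(A)$ with $Aw=\|A\|u$. Then $u^*A=\|A\|w^*$ and
\begin{equation}\label{svd}
A=\|A\|\,uw^*+O(\|A\|^{-1}).
\end{equation}
Multiplying $A$ by a bounded element of $\SL_2(\C)$ on the right (resp.\ left) moves the line $\C u$ (resp.\ $\C w$) by $O(\|A\|^{-2})$.

\subsection*{Gauges}
Let $\Ga$ be convex cocompact, with word length $|\cdot|$ and Gromov boundary $\partial\Ga$. A \emph{gauge} on $\Ga$ is a function of one of the forms
$$\dd(\ga)=\delta_\Ga\operatorname{dist}(o,\ga o)\qquad\text{or}\qquad\dd(\ga)=\psi_\vv(\mu(\rho(\ga))).$$
Here $o\in\mathbb H^3$. In the second form, $\rho$ is a faithful Zariski dense representation which is Anosov for a minimal parabolic subgroup, $\mu$ is the Cartan projection, and $\psi_\vv$ is the linear form tangent to the growth indicator at an interior vector $\vv$ of the limit cone \cite[Theorem 3.1]{CO}. If $\dd$ is a gauge, so is $\ga\mapsto\dd(\ga^{-1})$.

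Let $\nu$ be the associated Patterson-Sullivan probability measure on $\partial\Ga$. Let $\mathcal O(\ga)\subset\partial\Ga$ be the shadow, seen from $e$, of a word ball of large fixed radius about $\ga$. We use only the following standard facts; see \cite{Su1} for the first form and \cite{KLP,PS,LO} for the second.
\begin{itemize}
\item[(G1)] $C^{-1}|\ga|-C\le\dd(\ga)\le C|\ga|+C$. Multiplying $\ga$ by a generator on either side changes $\dd(\ga)$ by $O(1)$. If $|\ga\ga'|=|\ga|+|\ga'|$, then $\dd(\ga\ga')=\dd(\ga)+\dd(\ga')+O(1)$.
\item[(G2)] $\nu$ is quasi-invariant, $\nu(\mathcal O(\ga))\asymp e^{-\dd(\ga)}$, and $\nu(E)\asymp e^{-\dd(\ga)}\nu(\ga^{-1}E)$ for Borel $E\subset\mathcal O(\ga)$.
\end{itemize}
Put $S_R=\{\ga:|\dd(\ga)-R|\le C_0\}$. Our statements hold for every large $C_0$, and we increase it a bounded number of times without comment. The shadows of $S_R$ cover $\partial\Ga$ with bounded multiplicity, so $\#S_R\asymp e^R$. For $x\in\partial\Ga$, let $x_R\in S_R$ be a measurably chosen point on a geodesic ray from $e$ to $x$.

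By (G1) and (G2), $\nu$ is non-atomic, fully supported and doubling. The complement of $\ga^{-1}\mathcal O(\ga)$ has uniformly small diameter when the radius of the shadows is large. So the Lebesgue density theorem gives
\begin{itemize}
\item[(G3)] For every Borel set $E$ and almost every $x\in E$, we have $\nu(x_R^{-1}E)\to1$ as $R\to\infty$.
\end{itemize}

\subsection*{Blocks}
We identify an element of $\Ga$ with its lexicographically first geodesic word. This class of words is closed under taking subwords. For $\ga\in S_n$ and $0<s<n$, let $\ga(s)$ be the shortest prefix with $\dd\ge s$, or $\ga$ if there is none. Put $\ga(0)=e$, $\ga(n)=\ga$ and
$$\ga[a,b]=\ga(a)^{-1}\ga(b)\in S_{b-a}.$$
The \emph{$R$-blocks} of $\ga$ are $\ga_j=\ga[(j-1)R,jR]$ for $1\le j\le k=\lfloor n/R\rfloor$. A family of subsets of $S_n$ is \emph{negligible} if its cardinality is $O(e^{(1-c)n})$ for some $c>0$.

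\begin{lemma}\label{count}
For every $\theta>0$ there is $\beta>0$ such that the following holds for all $R\ge1$. Suppose that for each $j$, at most $\beta e^R$ values of $\ga_j$ are declared bad, in a way that may depend on the part of $\ga$ before this block. Then only $O_R(2^{-k}e^n)$ elements of $S_n$ have $\theta k$ or more bad blocks. The same holds with ``after'' in place of ``before''.
\end{lemma}

\begin{proof}
The number is $O_R(2^k(Ce^R)^k\beta^{\theta k})$, with $C$ independent of $R$.
\end{proof}

\subsection*{The general theorem}
Let $\Ga_1,\Ga_2$ be convex cocompact, with gauges $\dd_1,\dd_2$. Let $\mathcal V$ be the set of $g\in\PSL_2(\C)$ such that $\Ga_1\cap g^{-1}\Ga_2g$ has finite index in $\Ga_1$. Note that $\Ga_2\mathcal V\Ga_1=\mathcal V$. A pair $(X,Y)\in\Ga_1\times\Ga_2$ is \emph{accidental} if $\tr^2X=\tr^2Y$ but $Y\ne gX^{\pm1}g^{-1}$ for all $g\in\mathcal V$.

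\begin{theorem}\label{gen}
If $\Ga_1$ is transcendental, there exists $\eta>0$ such that only $O(e^{(1-\eta)n})$ elements $X\in\Ga_1$ belong to an accidental pair $(X,Y)$ with $\dd_1(X)\le n$ and $\dd_2(Y)\le n$.
\end{theorem}

We keep these hypotheses through Section \ref{sec:iso}.

\begin{lemma}\label{curve}
There are a smooth connected complex algebraic curve $\mathcal C$, points $t_0,t_*\in\mathcal C$, and algebraic families $\ga\mapsto\ga_t$, $t\in\mathcal C$, of irreducible representations of $\Ga_1$ and $\Ga_2$ in $\SL_2(\C)$, such that:
\begin{enumerate}
\item at $t_0$ they lift the inclusions, and some element of $\Ga_1$ has non-constant trace;
\item an equality $\tr X_t=\pm\tr Y_t$ which holds at $t_0$ holds on $\mathcal C$;
\item the representation of $\Ga_1$ at $t_*$ is discrete and faithful;
\item every neighborhood of $t_*$ contains a point $t$ with $\tr\ga_t\in[-2,2]$ for some $\ga\in\Ga_1-\{e\}$.
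\end{enumerate}
\end{lemma}

\begin{proof}
Lift both groups to $\SL_2(\C)$ \cite{Cul}. Let $V$ be the Zariski closure over $\overline{\mathbb Q}$ of the resulting point in the product of the representation varieties. It is irreducible, and (2) holds on it. A trace with a transcendental value is non-constant on $V$. Take an irreducible curve in $V$ through our point on which this trace is non-constant. Normalize it, and remove the finitely many parameters where either representation is reducible. This gives (1) and (2).

Consider the set of $t$ at which all non-trivial elements of $\Ga_1$ are loxodromic. Convex cocompactness is an open condition, so $t_0$ lies in a component $\Omega$ of the interior of this set. A non-constant regular function omits only finitely many values, so $\Omega\ne\mathcal C$. Any $t_*\in\partial\Omega$ satisfies (4). On $\Omega$, the fixed points of the elements move holomorphically. They do not collide, since a collision gives a non-trivial commutator of trace $2$. By the $\lambda$-lemma the actions on the limit sets are conjugate, so all these representations are discrete and faithful \cite{Su2}. This passes to the limit $t_*$ by \cite{Jor}.
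\end{proof}

Note that $t\mapsto\tr\ga_t$ is non-zero at $t_0$ and has $O(|\ga|)$ zeros on $\mathcal C$.

\section{Large deviations and bifurcation}\label{sec:ld}

Let $(\Ga,\dd)$ be either of the two groups with its gauge.

\begin{proposition}\label{ld}
There is a continuous function $L:\mathcal C\to[0,\infty)$ with the following properties. Let $D\subset\mathcal C$ be compact and $\e>0$. Each statement below holds for $\ga\in S_n$ outside a negligible set, with constants depending only on $D$ and $\e$.
\begin{enumerate}
\item $\|\ga_t\|\le e^{(L(t)+\e)n}$ for all $t\in D$ simultaneously.
\item For given $t\in D$ and a given unit vector $v$, both $\|\ga_tv\|$ and $\|v^*\ga_t\|$ are at least $e^{(L(t)-\e)n}$.
\item If $L>0$ on $D$, then for given $t\in D$ and a given matrix $M$ of norm one, $|\tr(M\ga_t)|\ge e^{(L(t)-\e)n}$.
\end{enumerate}
Moreover, if $L(t)>0$ and $r_R\to0$, then
\begin{equation}\label{angle}
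\sup_{\|v\|=1}\#\{\ga\in S_R:|u(\ga_t)\wedge v|\le r_R\}=o(e^R).
\end{equation}
\end{proposition}

\begin{proof}
Fix $t$ and put $f_R(x)=R^{-1}\log\|(x_R)_t\|$. The function $\liminf_Rf_R$ is $\Ga$-invariant, so by (G3) it equals a constant $L=L(t)$ almost everywhere. To obtain convergence we argue as in \cite{KW}. Choose $R_0$ so that
$$E=\{x:f_R(x)>L+\e\text{ for all integers }R\in[1/\e,R_0]\}$$
has measure less than $\e$. By (G2), $\nu\{x:x_s^{-1}x\in E\}\ll\e$ for all $s$. Starting from $s=0$, advance by $1$ if $x_s^{-1}x\in E$, and otherwise by an integer witnessing that $x_s^{-1}x\notin E$. Submultiplicativity gives
$$Rf_R(x)\le(L+O(\e))R+O\big(R_0+\#\{s<R:x_s^{-1}x\in E\}\big).$$
Hence $\limsup\int f_R\,d\nu\le L$. As the $f_R$ are bounded, $f_R\to L$ in measure.

If $L>0$, the lines $\C u((x_R)_t)$ converge almost everywhere to an equivariant map $\xi:\partial\Ga\to\mathbb P^1(\C)$. If $\xi_*\nu$ had an atom, then by (G3) it would have atoms of mass arbitrarily close to $1$. It would then be an invariant Dirac mass, contrary to irreducibility. So $\xi_*\nu$ is non-atomic, and \eqref{angle} follows from (G2). Now use $\|v^*A\|\ge\|A\||v^*u(A)|$ if $L>0$, and $\|v^*A\|\ge\|A\|^{-1}$ if $L=0$. Uniformly in $v$, all but $o(e^R)$ elements of $S_R$ satisfy
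$$e^{(L-\e)R}\le\|v^*\ga_t\|\le\|\ga_t\|\le e^{(L+\e)R}.$$

Fix a large $R$. For $t'$ near $t$, these norms change by a factor of at most $2$. Apply Lemma \ref{count} with $\theta=\e$, once to the upper bound and once to the lower bound. For the lower bound on the $j$-th block, use the normalization of the row vector $v^*(\ga_1\cdots\ga_{j-1})_{t'}$. A bad block changes a norm by a factor $e^{O(R)}$. We obtain (1) and the row vector case of (2) near $t$, with exponents $L(t)\pm O(\e)$. Thus $L$ is continuous, and compactness gives these statements on $D$. The column vector case follows by using the gauge $\dd(\ga^{-1})$, which has the same $L$ because $\|A^{-1}\|=\|A\|$.

For (3), write $\ga_t=AB$, with $A$ and $B$ coming from the two halves of $\ga$. By (1) and (2), we may assume that $\|MA\|$ and $\|B\|$ are $e^{(L+O(\e))n/2}$. Since $|\det MA|\le1$, the expansion \eqref{svd} holds for $MA$, with unit vectors $u',w'$. Applying (2) to $B$, we may assume that $|w'^*u(B)|$ and $|w(B)^*u'|$ are at least $e^{-O(\e)n}$. Then \eqref{svd} gives (3).
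\end{proof}

\begin{lemma}\label{tail}
Suppose that $L>0$ on a compact set $D$. Uniformly in $t\in D$ and unit vectors $v$,
$$\sum_{\ga\in S_n}\ \max_{\ga'\text{ a suffix of }\ga}\log\frac{\|\ga'_t\|}{\|\ga'_tv\|}\ll e^n.$$
The same holds for prefixes and row vectors.
\end{lemma}

\begin{proof}
Let $s\le n$ be large and $\ga''=\ga[n-s,n]$. By Proposition \ref{ld}, all but $O(e^{n-cs})$ elements have two properties: $\|\ga''_tv\|\ge e^{-0.1Ls}\|\ga''_t\|$, and $\|\ga'_t\|\ge e^{0.9L\dd(\ga')}$ for every suffix $\ga'$ containing $\ga''$. The lines $\C w(\ga'_t)$ of these suffixes are then within $O(e^{-1.8Ls})$ of each other. Hence $|w(\ga'_t)^*v|\gg e^{-0.1Ls}$ for all of them, and the maximum is $O(s)$. It is always $O(n)$. Summing over $s$ proves the first claim, and the second is symmetric.
\end{proof}

Now take $\Ga=\Ga_1$. By discreteness, $\#\{\ga:\|\ga_{t_*}\|\le r\}=O(r^4)$, so $L(t_*)>0$. Fix a local coordinate on a disc about $t_*$ on which $L>0$.

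\begin{proposition}\label{bif}
Every neighborhood of $t_*$ supports a smooth function $\varphi\ge0$ with $\int L\,\Delta\varphi>0$.
\end{proposition}

\begin{proof}
Take $t$ and $\ga$ from Lemma \ref{curve}(4), and $\varphi$ with $\varphi(t)>0$. For a nowhere zero holomorphic matrix function $A$, put
$$\Phi(A)=\int\log\|A\|\,\Delta\varphi.$$
This is non-negative by subharmonicity. The logarithm of the spectral radius of $\ga$ is subharmonic and non-negative. It vanishes at $t$ but not identically near $t$, so it is not harmonic near $t$. Hence $\Phi(\ga^N)\to\infty$. Let $W=\ga^N$ with $N$ large, and $r=\dd(W)$. The constants below do not depend on $N$.

There is a finite set $F_0$ such that for all $A,B\in\Ga$, the path $AfWf'B$ is geodesic up to bounded error for some $f,f'\in F_0$. Let $X$ be uniform in $S_n$. It follows that, for a larger fixed finite set $F$, each $r$-block of $X$ lies in $FWF$ with probability $\gg e^{-r}$. Call such a block \emph{marked}.

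Cut $X$ at both ends of every marked block, so that $X=P_1\cdots P_q$. Put $\loss(P,M)=\log(\|P\|\|M\|/\|PM\|)\ge0$. Then
$$\log\|X\|=\sum_i\log\|P_i\|-\sum_i\loss(P_i,P_{i+1}\cdots P_q).$$
We have
$$\loss(P,M)\le\min\Big\{\log\frac{\|P\|}{\|Pu(M)\|},\ \log\frac{\|M\|}{\|w(P)^*M\|}\Big\}.$$
Fix the position of a block. Bound the loss at its left end by the first expression, and sum over the part of $X$ before the block using Lemma \ref{tail}. Bound the loss at its right end by the second expression, and sum over the part after it. A marked block has $O(1)$ possible values. So the expectation of these two losses, restricted to the event that the block is marked, is $O(e^{-r})$ at each parameter.

Since $\Phi\ge0$ on the unmarked pieces, we obtain
$$\mathbb E\,\Phi(X)\ge\lfloor n/r\rfloor e^{-r}\big(c\,\Phi(W)-C\big).$$
Choose $N$ with $c\,\Phi(W)>C$. Finally, $n^{-1}\mathbb E\,\Phi(X)\to\int L\,\Delta\varphi$ by Proposition \ref{ld}.
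\end{proof}

\section{Localization of the zeros of a trace}\label{sec:loc}

Let $n\to\infty$ along a sequence. Let $X\in S_n$ be a random element of either group which has \emph{full entropy}, meaning that its Shannon entropy is $H(X)=n+o(n)$. Then negligible sets have probability tending to zero. We say \emph{typically} for ``with probability tending to one''.

For an arc $I=[a,b]\subset\R/\Z$, put $X_I=X[an,bn]$. If $I$ passes through $0$, let $X_I$ be the product of its two pieces in cyclic order. For the whole circle, $X_I=X$. We write $X_I(t)$ for the matrix at $t$, and define the \emph{deficit}
$$D_X(I,t)=|I|L(t)-\frac1n\log\|X_I(t)\|.$$

\begin{proposition}\label{loc}
Let $\DD$ be a closed coordinate disc with $L\ge L_0>0$ near $\DD$. Fix arcs $I,I'$, a number $\e>0$ and an integer $k\ge3$. Typically the following hold.
\begin{enumerate}
\item $D_X(I,t)\ge-o(1)$ for all $t$ near $\DD$.
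\item For a constant $c=c(I,\e)>0$, every $t\in\DD$ with $|\tr X_I(t)|\le e^{(|I|L(t)-\e)n}$ is within $e^{-cn}$ of a zero of $\tr X_I$. Here $I$ may be the whole circle.
\item If $I$ and $I'$ have disjoint interiors, no $t\in\DD$ satisfies both $D_X(I,t)\ge\e$ and $D_X(I',t)\ge\e$.
\item For every zero $t\in\DD$ of $\tr X$, some arc $J=[\frac jk,\frac{j+2}k]$ has $D_X(J,t)\ge L_0/(10k)$.
\end{enumerate}
\end{proposition}

By submultiplicativity, and by Cauchy's estimate on discs of radius $1/n$, (1) implies
\begin{align}
D_X(I',t)&\ge D_X(I,t)-o(1)\quad\text{if }I\subset I',\label{mono}\\
\|X_I(t')-X_I(t)\|&\le|t'-t|\,e^{(|I|L(t)+o(1))n}\quad\text{if }|t'-t|\le1/n.\label{cauchy}
\end{align}

\begin{proof}
Part (1) is Proposition \ref{ld}(1).

For (2), use Proposition \ref{ld}(3), together with Proposition \ref{ld}(2) if $I$ has two pieces. By Fubini's theorem and Markov's inequality, typically the set
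$$\mathcal B=\{t\text{ near }\DD:|\tr X_I(t)|\le e^{(|I|L(t)-\e/4)n}\}$$
has area at most $e^{-3cn}$ for some $c>0$. Suppose that $t$ is as in (2), with no zero within $e^{-cn}$. On this disc the function
$$|I|L(t)+\frac\e{20}-\frac1n\log|\tr X_I|$$
is harmonic, and it is positive by (1). It is at least $\e$ at the center, hence at least $\e/3$ on the disc of half the radius, by Harnack's inequality. That disc lies in $\mathcal B$, contradicting the bound on the area.

For (3), the first inequality and (2) place $t$ within $e^{-cn}$ of a zero $t'$ of $\tr X_I$. The second inequality and \eqref{cauchy} give $D_X(I',t')\ge\min(\e,c)/2$. For each value of the part of $X$ outside $I'$ there are $O(n)$ candidates for $t'$. By Proposition \ref{ld}(2), each leaves only an exponentially small proportion of the choices for the part inside $I'$. So (3) fails on a negligible set.

For (4), let $A_j=X_{[j/k,(j+1)/k]}(t)$ and $a=L(t)n/k$. If no such $J$ exists, then $\|A_jA_{j+1}\|\ge e^{1.9a}$ for all $j\in\Z/k\Z$. By (1) and \eqref{svd},
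$$A_j/\|A_j\|=u_jw_j^*+O(e^{-1.6a}),\qquad|w_j^*u_{j+1}|\ge e^{-0.2a}.$$
Expand the trace of the product of these matrices. The main term is $\prod_jw_j^*u_{j+1}$. A term containing $s\ge1$ errors loses at most $2s$ of these factors, so it is $O(e^{-1.2a})$ times the main term. Hence $\tr X(t)\ne0$.
\end{proof}

Conversely, for $\Ga_1$ every arc accounts for some zero near $t_*$.

\begin{proposition}\label{exist}
Let $\Ga=\Ga_1$. For every arc $I$ and every neighborhood $U$ of $t_*$, there is $\e>0$ such that typically $\tr X$ has a zero $t\in U$ with $D_X(I,t)\ge\e$.
\end{proposition}

\begin{proof}
Take $\varphi$ from Proposition \ref{bif}, supported in the interior of $U$. It suffices to find a point of its support where the deficit of $I$ is bounded below. Indeed, $|\tr X|\le2\|X_I\|\|X_{I^c}\|$, so Proposition \ref{loc}(2) then gives an exponentially close zero of $\tr X$. By \eqref{cauchy}, the deficit is bounded below at that zero too.

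In this proof we use the Hilbert-Schmidt norm and the exterior product of $M_2(\C)=\C^4$. For a holomorphic matrix function $A$ we have $\Delta\log\|A\|=2\|A\wedge A'\|^2/\|A\|^4$.

Let $\theta$ be small and $\e$ much smaller. Suppose that $D_X(I,\cdot)<\e$ on the support of $\varphi$. Write $A=X_I=A_1BA_2$, where $A_1$ and $A_2$ come from arcs of length $\theta$. Fix $t$ in the support and put $L=L(t)$. By Proposition \ref{loc}(1), $\|A_i(t)\|=e^{(\theta L+O(\e))n}$. For one of the four matrix units $M$, the function $G=G_M=A_1MA_2$ satisfies $\|G\|\ge\|A_1\|\|A_2\|/2$ at $t$. Thus
$$\|A(t)\|=e^{(|I|L+O(\e))n},\qquad\|G(t)\|=e^{(2\theta L+O(\e))n},$$
and the corresponding upper bounds hold within $1/n$ of $t$.

The exterior square of the map $Z\mapsto A_1ZA_2$ has norm at most $\max_i\|A_i\|^2$. So within $1/n$ of $t$,
$$\|A\wedge G\|\le\max_i\|A_i\|^2\,\|B\|\le e^{(|I|L+O(\e))n}.$$
Multiply $A$ and $G$ by constants so that both have norm one at $t$. By Cauchy's estimate, at $t$ the derivatives $A'$ and $G'$ are at most $e^{O(\e)n}$, while
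$$\|A\wedge G\|+\|A'\wedge G+A\wedge G'\|\le e^{-(2\theta L-O(\e))n}.$$
So $G(t)$ is exponentially close to a unimodular multiple of $A(t)$, and $\|A\wedge A'\|=\|G\wedge G'\|+o(1)$ at $t$. Therefore, on the support of $\varphi$,
$$\Delta\log\|A\|\le2\sum_M\Delta\log\|G_M\|+o(1).$$
Now integrate against $\varphi$, with the original $A$ and $G_M$. Since $\log\|G_M\|=O(\theta n)$, the right side gives $O(\theta n)$. The left side gives $(|I|\int L\,\Delta\varphi-O(\e))n$. This is a contradiction for small $\theta$.
\end{proof}

\section{Recovering a word from the zeros}\label{sec:dec}

In this section $\Ga=\Ga_1$ and $L_*=L(t_*)$. Discreteness at $t_*$ enters through the following lemma.

\begin{lemma}\label{list}
For every $\e>0$ there are $\e'>0$, a neighborhood $U$ of $t_*$, and sets $\mathcal G_m\subset S_m$ with negligible complement, such that for all large $m$, all $t\in U$ and all unit vectors $v$,
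$$\#\{\ga\in\mathcal G_m:\|\ga_t^{-1}v\|\le e^{-(L_*-\e')m}\}\le e^{\e m}.$$
\end{lemma}

\begin{proof}
We first claim that, uniformly in $a,b\ge0$ and $v$,
\begin{equation}\label{lens}
\#\{\ga\in\Ga:\|\ga_{t_*}\|\le e^{a+b},\ \|\ga_{t_*}^{-1}v\|\le e^{-a+b}\}\le Ce^{Cb}.
\end{equation}
Use the upper half-space model, with $\C v$ at infinity and the point $o$ fixed by $\operatorname{SU}(2)$ at $(0,1)$. The point $\ga_{t_*}o=(x,y)$ satisfies $y\ge e^{2a-2b}$ and $1+|x|^2+y^2\le2ye^{2a+2b}$. So it is within $O(b+1)$ of $(0,e^{2a})$, and Lemma \ref{curve}(3) gives \eqref{lens}.

Let $\e'$ be small and $R$ large. For the $R$-blocks $\ga_1,\dots,\ga_k$ of $\ga\in S_m$, put $x_j=\log\|(\ga_j)_{t_*}\|-L_*R$. Let $\mathcal G_m$ be the set where $\sum_jx_j^+\le\e'm$. Its complement is negligible by Proposition \ref{ld}(1) and Lemma \ref{count}. Choose $U$ so that $\|\sigma_t^{-1}\sigma_{t_*}\|\le2$ for all $\sigma\in S_R$ and $t\in U$.

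Let $\ga$ belong to the set being counted. Let $v_j$ be the normalization of $(\ga_1\cdots\ga_j)_t^{-1}v$, and put $y_j=\log\|(\ga_j)_{t_*}^{-1}v_{j-1}\|+L_*R$. Then $y_j\ge-x_j$ and $\sum_jy_j\le\e'm+k+O_R(1)$. Hence the integers $b_j=\lceil\max(x_j,y_j,0)\rceil$ have sum at most $B=3\e'm+2k+O_R(1)$.

There are at most $2^{B+k}$ such sequences $(b_j)$. Given the sequence and the earlier blocks, \eqref{lens} leaves at most $Ce^{Cb_j}$ choices for $\ga_j$. The total is $e^{O(\e'+1/R)m}$.
\end{proof}

Fix a non-principal ultrafilter $\omega$ on our sequence of $n$. For a sequence of random variables $Z$, put $\HH(Z)=\lim_\omega H(Z)/n$, and define $\HH(Z\mid Z')$ likewise.

For a finite union $N$ of arcs, let $\langle X\rangle_N$ be the tuple of the corresponding subwords of $X$. Specifying where a word is cut costs $O(\log n)$, which does not affect $\HH$. Clearly $\HH(\langle X\rangle_N)\le|N|$. Applying this to the complement of $N$ as well, and using full entropy, we get
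\begin{equation}\label{add}
\HH(\langle X\rangle_N)=|N|.
\end{equation}

\begin{definition}
Suppose that $Z$ determines a list of $O(n)$ points of $\mathcal C$. We say that $Z$ \emph{locates} $p\in\R/\Z$ with precision $c>0$ if the following holds. For every neighborhood $U$ of $t_*$ and every arc $I$ with $p$ in its interior, there is $\e>0$ such that typically some zero $t\in U$ of $\tr X$ with $D_X(I,t)\ge\e$ lies within $e^{-cn}$ of the list.
\end{definition}

\begin{proposition}\label{dec}
Suppose that $Z$ locates every point of a closed set $K\subset\R/\Z$ with the same precision $c$. Then for every finite union of arcs $N\supset K$,
$$\HH(\langle X\rangle_N\mid Z)\le|N|-|K|,$$
where $|K|$ is the Lebesgue measure of $K$.
\end{proposition}

\begin{proof}
We claim that if $\tau$ is small in terms of $c$, $p\in K$ and $0\notin[p-2\tau,p+\tau]$, then
\begin{equation}\label{step}
\HH\big(\langle X\rangle_{[p,p+\tau]}\ \big|\ \langle X\rangle_{[p-2\tau,p]},\,Z\big)=0.
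\end{equation}
Fix $\e>0$ and $0<\theta<1/7$. Take $\e'$ and $U$ from Lemma \ref{list}, and shrink $U$ so that $L\ge L_*-\e'/2$ on it. Put
$$I=[p-\theta\tau,p+\theta\tau],\quad A=X_{[p-2\tau,p-\theta\tau]},\quad B=X_{[p+\theta\tau,p+\tau]},\quad P=X_{I^c}.$$
Thus $P$ begins with $B$ and ends with $A$. Let $t$ be a located zero for $I$, well inside $U$, and let $\hat t$ be the nearby point of the list. Write $L=L(\hat t)$, $u=u(P(t))$ and $w=w(P(t))$.

By Proposition \ref{loc}(3), typically $D_X(I^c,t)\le o(1)$. At $t$ we have
$$\|B^{-1}u\|\le\frac{\|B^{-1}P\|}{\|P\|},\qquad\|w^*A^{-1}\|\le\frac{\|PA^{-1}\|}{\|P\|},\qquad|w^*X_Iu|\ll\frac{\|X_I\|}{\|P\|^2}.$$
The last bound follows from $\tr(X_IP)=0$ and \eqref{svd}. Bound the numerators by Proposition \ref{loc}(1), and move to $\hat t$ by \eqref{cauchy}. Since $\tau$ is small, at $\hat t$ we obtain
\begin{gather*}
\|B^{-1}u\|\le e^{-((1-\theta)\tau L-o(1))n},\qquad\|w^*A^{-1}\|\le e^{-((2-\theta)\tau L-o(1))n},\\
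|w^*X_Iu|\le e^{-5\tau Ln}.
\end{gather*}

Consider a second typical outcome with the same $A$, $X_I$ and $\hat t$, and denote its other data by $\tilde B,\tilde u,\tilde w$. Since $\det A=1$, the second inequality gives $|w\wedge\tilde w|\le e^{-((4-2\theta)\tau L-o(1))n}$. We have $\|X_I^{\pm1}\|\le e^{(2\theta\tau L+o(1))n}$, so the third gives $|u\wedge\tilde u|\le e^{-3\tau Ln}$. The first now shows that
$$\|\tilde B(\hat t)^{-1}u\|\le e^{-((1-\theta)\tau L-o(1))n}.$$
Typically $\tilde B\in\mathcal G_{(1-\theta)\tau n}$, so Lemma \ref{list} leaves at most $e^{\e\tau n}$ values for $\tilde B$. Given $Z$, the point $\hat t$ has $O(n)$ possible values. The right half of $I$ costs $\theta\tau$. So the left side of \eqref{step} is at most $(\e+\theta)\tau$, which proves the claim.

Now let $\tau=1/k$. By averaging, some translate of $\tau\Z/\Z$ has at least $k|K|$ points in $K$. Reveal $\langle X\rangle_N$ from left to right, cutting at the points of this grid. Each step costs at most its length. By \eqref{step}, a step that starts in $K$ costs nothing, except for $O_N(1)$ steps near $0$ or $\partial N$. The total is at most $|N|-|K|+O_N(\tau)$. Let $\tau\to0$.
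\end{proof}

\section{Coincidences of traces}\label{sec:proof}

Choose $t_1$ near $t_0$ so that both representations at $t_1$ are faithful and convex cocompact, and some element of $\Ga_1$ has different lengths at $t_0$ and $t_1$. Consider the self-joinings
$$\Delta_i=\{(\ga_{t_0},\ga_{t_1}):\ga\in\Ga_i\}<G=\PSL_2(\C)\times\PSL_2(\C).$$
We identify $\Ga_1$ with $\Delta_1$. In this section we deduce Theorem \ref{gen} from the following proposition.

\begin{proposition}\label{iso}
There is $\eta_0>0$ such that the following holds for all large $m$. If $g,g'\in G$ and $gAg'\in\Delta_2$ for at least $e^{(1-\eta_0)m}$ elements $A\in S_m\subset\Delta_1$, then $\Delta_1\cap g^{-1}\Delta_2g$ has finite index in $\Delta_1$.
\end{proposition}

We also need some linear algebra.

\begin{lemma}\label{tri}
Let $\phi_1,\phi_2,\phi_3$ be linear automorphisms of $M_2(\C)$ with $\tr(\phi_1(A)\phi_2(B)\phi_3(C))=\tr(ABC)$ for all $A,B,C$. Then there are invertible matrices $g,g'$ such that
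$$\phi_1(A)=gAg',\qquad\phi_1(A)\phi_2(B)\phi_3(C)=gABCg^{-1}.$$
\end{lemma}

\begin{proof}
Define a linear automorphism $\Psi$ by $\tr(\Psi(D)\phi_3(C))=\tr(DC)$. Then $\phi_1(A)\phi_2(B)=\Psi(AB)$. Since $\Psi$ is onto, $\phi_1(1)$ and $\phi_2(1)$ are invertible. It follows that $A\mapsto\Psi(A)\Psi(1)^{-1}$ is an algebra automorphism, so $\Psi(A)=gAg^{-1}\Psi(1)$ for some $g$. Thus $\phi_1(A)=gAg^{-1}\phi_1(1)$. The definition of $\Psi$ gives $\Psi(1)\phi_3(C)=gCg^{-1}$, and the second formula follows.
\end{proof}

\subsection*{Proof of Theorem \ref{gen} assuming Proposition \ref{iso}}
Suppose that the theorem fails. By the pigeonhole principle, along a sequence $n\to\infty$ there are sets $\mathcal E_n\subset S_n\subset\Ga_1$ of size $e^{n-o(n)}$ such that each $X\in\mathcal E_n$ belongs to an accidental pair $(X,Y)$. Here $Y=Y(X)$ lies in one shell $S_{n'}\subset\Ga_2$ with $n'\le n+o(n)$, and $\tr X=\pm\tr Y$ on $\mathcal C$ with a fixed sign. Let $X$ be uniform in $\mathcal E_n$.

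\medskip\noindent\textbf{Step 1: $Y$ has full entropy.}
By Proposition \ref{exist}, the list of zeros of $\tr Y$ locates every point of the circle. So Proposition \ref{dec} gives $\HH(X\mid Y)=0$. This holds for every $\omega$. Hence $n'=n+o(n)$ and $Y$ has full entropy. The same argument applies to any subsets of $\mathcal E_n$ of size $e^{n-o(n)}$.

Apply Proposition \ref{ld}(3) to $X$ and Proposition \ref{ld}(1) to $Y$ at $t_*$. They show that the exponent of $\Ga_2$ at $t_*$ is at least $L_*>0$. So Proposition \ref{loc} applies to both $X$ and $Y$ on a disc $\DD$ about $t_*$, with a common $L_0$.

\medskip\noindent\textbf{Step 2: matching places in $X$ and $Y$.}
Let $U_j\subset\DD$ be discs shrinking to $t_*$. For arcs $I,J$ with rational endpoints and $i,j\ge1$, consider the event
$$\mathcal A(I,J,i,j):\quad D_X(I,t)\ge\tfrac1i\text{ and }D_Y(J,t)\ge\tfrac1i\text{ for some zero }t\in U_j\text{ of }\tr X.$$
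Enumerate these events, and replace $\mathcal E_n$ by the largest atom of the partition generated by the first $\lfloor\log n\rfloor$ of them. Each event now has probability $0$ or $1$ for large $n$. We say that it \emph{holds} if its probability is $1$ for $\omega$-almost all $n$.

Let $\mathcal K\subset(\R/\Z)^2$ be the set of $(p,q)$ with the following property: for all $j$ and all rational arcs $I,J$ containing $p,q$ in their respective interiors, $\mathcal A(I,J,i,j)$ holds for some $i$. This set is closed.

Its first projection is onto. Indeed, let $I_j$ shrink to $p$. By Proposition \ref{exist} for $X$ and Proposition \ref{loc}(4) for $Y$, the event $\mathcal A(I_j,J_j,i_j,j)$ holds for some $i_j$ and some arc $J_j$ of length $2/j$. If the $J_j$ accumulate at $q$, then $(p,q)\in\mathcal K$ by \eqref{mono}.

From now on let $J_1,J_2,J_3$ be the three closed thirds of $[0,1]$, and put
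$$K_a=\{p:(p,q)\in\mathcal K\text{ for some }q\in J_a\}.$$
These closed sets cover the circle. We claim that for every finite union of arcs $N\supset K_a$,
\begin{equation}\label{link}
\HH(\langle X\rangle_N\mid\langle Y\rangle_{J_a})\le|N|-|K_a|.
\end{equation}

Fix a large $k$, and let $J'$ be $J_a$ enlarged by $4/k$ at each end. Let $(p,q)\in\mathcal K$ with $q\in J_a$. Take any $j$ and any rational arc $I$ about $p$, and take $J$ about $q$ of length at most $1/k$. Let $t$ be the zero given by $\mathcal A(I,J,i,j)$. By Proposition \ref{loc}(4), some arc of length $2/k$ has $Y$-deficit at least $L_0/(10k)$ at $t$. By Proposition \ref{loc}(3) it meets $J$, so it lies in $J'$. Thus $D_Y(J',t)\ge L_0/(20k)$ by \eqref{mono}.

By Proposition \ref{loc}(2), $t$ is within $e^{-cn}$ of a zero of $\tr Y_{J'}$, where $c$ does not depend on $p$, $I$ or $j$. So $\langle Y\rangle_{J'}$ locates $K_a$ with uniform precision. Proposition \ref{dec} gives \eqref{link} up to an error $8/k$, and $k$ is arbitrary.

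\medskip\noindent\textbf{Step 3: three independent subwords.}
By \eqref{add} for $X$ and $Y$, and by \eqref{link},
$$0\le\HH(\langle Y\rangle_{J_a}\mid\langle X\rangle_N)=\tfrac13+\HH(\langle X\rangle_N\mid\langle Y\rangle_{J_a})-|N|\le\tfrac13-|K_a|.$$
Since the $K_a$ cover the circle, each has measure exactly $1/3$. Hence
\begin{equation}\label{det}
\HH(\langle Y\rangle_{J_a}\mid\langle X\rangle_N)=0\qquad\text{whenever }N\supset K_a.
\end{equation}
For $\{a,b,c\}=\{1,2,3\}$, the complement of $K_b\cup K_c$ is open and non-empty, and these three open sets are disjoint. Choose in them closed arcs $I_a$ of a common length $\kappa>0$ which avoid $0$. Put $m=\kappa n$ and $A_a=X_{I_a}\in S_m$. Let $Z$ be the rest of the word $X$.

As $K_a$ avoids $I_b\cup I_c$, \eqref{det} gives $\HH(Y_{J_a}\mid Z,A_a)=0$. Pass to a subsequence on which these three conditional entropies are $o(n)$. Typically, each $Y_{J_a}$ then belongs to a list of $e^{o(n)}$ elements determined by $(Z,A_a)$. Fix the three indices in these lists, and the value of $Z$, by the pigeonhole principle. We obtain a set $\mathcal D\subset S_m^3$ of density $\alpha=e^{-o(n)}$ on which $Y_{J_a}$ is a function of $A_a$ alone.

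Rotate the words cyclically and relabel, replacing $Y$ by $Y^{-1}$ if the two cyclic orders disagree. For $(A_1,A_2,A_3)\in\mathcal D$, we get an accidental pair
$$X'=(A_1c_1)(A_2c_2)(A_3c_3),\qquad Y'=f_1(A_1)f_2(A_2)f_3(A_3),$$
with fixed $c_a\in\Ga_1$ and maps $f_a$ into $\Ga_2$. After changing the sign of the matrices $f_3(A_3)$ if necessary, $\tr X'=\tr Y'$ on $\mathcal C$.

\medskip\noindent\textbf{Step 4: linearity.}
Choose five independent uniform elements of $S_m$ in each of the three coordinates. By three applications of Jensen's inequality, all $125$ resulting triples lie in $\mathcal D$ with probability at least $\alpha^{125}$. The exponent $L$ is positive at $t_0$ and $t_1$. So by Proposition \ref{ld}(3), outside an event of exponentially small probability, the first four elements in each coordinate form a basis of $M_2(\C)$ at both parameters. We may therefore fix twelve such elements so that the set $\mathcal D'$ of admissible fifth triples has density at least $\alpha^{125}/2$.

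Work at $t_0$ or $t_1$, with one admissible fifth triple. The products $(A_2c_2)(A_3c_3)$ span $M_2(\C)$. By the trace identity, any linear relation among the five matrices $f_1(A_1)$ is therefore also a relation among the five matrices $A_1c_1$. So the first four values of $f_1$ form a basis, and $f_1(A_1)=\phi_1(A_1c_1)$ for all five, where $\phi_1$ is the linear automorphism determined by the first four. The same holds in the other coordinates. The maps $\phi_a$ do not depend on the fifth triple, and they satisfy the hypothesis of Lemma \ref{tri}.

Apply that lemma at $t_0$ and at $t_1$. We obtain $g,g'\in G$ such that
$$Y'=gX'g^{-1}\quad\text{and}\quad gA_1g'\in\Delta_2\qquad\text{on }\mathcal D'.$$
On $\mathcal D'$ the element $A_1$ takes $e^{m-o(m)}$ values. By Proposition \ref{iso}, the first component of $g$ lies in $\mathcal V$ when $n$ is large. So $(X',Y')$ is not accidental, a contradiction.\qed

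\section{Partial commensurations of self-joinings}\label{sec:iso}

We now prove Proposition \ref{iso}. Let $\zeta_i:\partial\Ga_i\to\mathbb P^1(\C)^2$ be the pair of boundary maps at $t_0$ and $t_1$, and let $\Lambda_i$ be its image. Each $\Lambda_i$ is the graph of a homeomorphism between two limit sets. Put
$$E(g)=\{x\in\partial\Ga_1:g\zeta_1(x)\in\Lambda_2\},\qquad Q=\{g\in G:g\Lambda_1\subset\Lambda_2\}.$$
These sets are closed, and $\Delta_2Q\Delta_1=Q$. The group $\Ga_2$ is cocompact on distinct triples of $\partial\Ga_2$, and $\PSL_2(\C)$ acts properly on distinct triples of $\mathbb P^1(\C)$. This gives the following compactness property.
\begin{itemize}
\item[(C)] If $E(g_j)$ converges in the Hausdorff topology to a set $E$ with at least three points, then a subsequence of $\Delta_2g_j$ converges to some $\Delta_2g$, and $E\subset E(g)$.
\end{itemize}
In particular, $\Delta_2\backslash Q$ is compact.

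\begin{lemma}\label{finite}
The set $\Delta_2\backslash Q$ is finite. Hence $\Delta_1\cap g^{-1}\Delta_2g$ has finite index in $\Delta_1$ for every $g\in Q$.
\end{lemma}

\begin{proof}
Let $\ell_0,\ell_1$ be the length functions of $\Ga_1$ at $t_0,t_1$. They are not proportional. To see this, pass to a finite index subgroup so that each factor is Zariski dense in a copy of $\PSL_2(\R)$ or $\PSL_2(\C)$. An isomorphism between such groups preserves lengths, and $\ell_0\ne\ell_1$. So by Goursat's lemma the self-joining is Zariski dense in the product, and its limit cone has interior by \cite{Ben}.

It suffices to show that $Q$ is discrete. Otherwise, after conjugating $\Delta_2$, there are $h_j=(h_j^0,h_j^1)\in Q-\{e\}$ tending to $e\in Q$. Since $\Lambda_2$ is a graph, both components of $h_j$ are non-trivial. Put $\e_j^s=\|\log h_j^s\|$, and pass to a subsequence so that $(\log h_j^s)/\e_j^s$ converges. A non-zero holomorphic vector field on $\mathbb P^1(\C)$ has at most two zeros. So for all but finitely many $x=(x^0,x^1)\in\Lambda_1$,
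$$\operatorname{dist}(h_j^sx^s,x^s)\asymp\e_j^s\qquad(s=0,1).$$

Suppose that such an $x$ is the attracting fixed point of $\ga\in\Delta_1$. Use coordinates in which $x=(0,0)$ and the repelling point is $(\infty,\infty)$. Choose $k_j\to\infty$ so that the first coordinate of $\ga^{-k_j}h_jx$ has modulus $\asymp1$. Since $\ga^k\in Q$ and $\Delta_2\backslash Q$ is compact, the sets $\ga^{-k}\Lambda_2$ are translates of $\Lambda_2$ by bounded elements. They all contain $(0,0)$ and $(\infty,\infty)$. Hence the second coordinate of $\ga^{-k_j}h_jx$ also has modulus $\asymp1$.

Thus $\e_j^s\asymp e^{-k_j\ell_s(\ga)}$, and
$$\frac{\ell_1(\ga)}{\ell_0(\ga)}=\lim_j\frac{\log\e_j^1}{\log\e_j^0}.$$
Every non-trivial element has a conjugate to which this applies. So $\ell_0$ and $\ell_1$ are proportional, a contradiction.
\end{proof}

On the Lie algebra of $G$ we use the maximum of the two norms. Let $G_\e$ be the exponential of the open $\e$-ball. By Lemma \ref{finite}, there is $\e_0>0$ such that each $g\in QG_{\e_0}$ has a unique expression $g=q\exp v(g)$ with $q\in Q$ and $\|v(g)\|<\e_0$. The function $v$ is left $\Delta_2$-invariant, and for $\ga\in\Delta_1$,
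\begin{equation}\label{drift}
v(g\ga)=\ga^{-1}v(g)\ga\qquad\text{whenever }\|\ga^{-1}v(g)\ga\|<\e_0.
\end{equation}

\begin{lemma}\label{null}
For all $\e,\beta>0$ and all sufficiently large $R$, every $g\notin QG_\e$ satisfies
$$\#\{\ga\in S_R:\mathcal O(\ga)\cap E(g)\ne\emptyset\}\le\beta e^R.$$
\end{lemma}

\begin{proof}
We first show that $\nu(E(g))=0$ for $g\notin Q$. By (G3), for almost every $x\in E(g)$ the sets $E(gx_R)=x_R^{-1}E(g)$ converge to $\partial\Ga_1$. By (C), $gx_R\in QG_{\e_0}$ for large $R$, and $v(gx_R)\to0$. The increments $x_R^{-1}x_{R+1}$ are bounded. So \eqref{drift} gives $g=qh$ with $q\in Q$ and $x_R^{-1}hx_R\to e$. Then $h=q^{-1}g\ne e$ fixes $\zeta_1(x)$. Each $q$ allows at most two such $x$, and $Q$ is countable. As $\nu$ is non-atomic, $\nu(E(g))=0$.

Suppose now that the lemma fails for $g_j$ and $R_j\to\infty$. By (G2), a Hausdorff limit of the sets $E(g_j)$ has positive measure. By (C) and the first paragraph, $\Delta_2g_j$ accumulates on $\Delta_2\backslash Q$. This contradicts $g_j\notin QG_\e$.
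\end{proof}

\subsection*{Proof of Proposition \ref{iso}}
Let $\mathcal S=\{A\in S_m:gAg'\in\Delta_2\}$. By Lemma \ref{finite}, it suffices to prove that $g\in Q$. Suppose that $g\notin Q$.

Fix a small $\theta>0$. For a given $A$, only a negligible set of $A'\in S_m$ have one of the Gromov products $(A|A')$, $(A^{-1}|A'^{-1})$ larger than $\theta m$. So if $\eta_0$ is small, for every $A\in\mathcal S$ there is $A'\in\mathcal S$ with both products at most $\theta m$. We have $AA'^{-1}\in g^{-1}\Delta_2g$, so the attracting fixed point of $AA'^{-1}$ lies in $E(g)$. The ray toward this point follows $A$ up to its last $\theta m+O(1)$ letters. Hence
\begin{equation}\label{meet}
\mathcal O(A[s,s'])\cap E(gA(s))\ne\emptyset\qquad(A\in\mathcal S,\ 0\le s<s'\le0.99m).
\end{equation}

Let $\beta$ be given by Lemma \ref{count} for the proportion $1/100$. For $\sigma\in\SL_2(\C)$, $u=u(\sigma)$ and traceless $v$, we have $\|\sigma^{-1}v\sigma\|\ge\|\sigma\|^2|u\wedge vu|$. The quadratic form $u\wedge vu$ is a product of two linear forms and has norm $\asymp\|v\|$. By \eqref{angle}, for the gauge and its inverse, we can therefore fix $R$ such that for every non-zero $v$ in the Lie algebra of $G$, each of the inequalities
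\begin{equation}\label{bad}
\|\ga^{-1}v\ga\|\le\|v\|,\qquad\|\ga v\ga^{-1}\|\le\|v\|
\end{equation}
has at most $\beta e^R$ solutions $\ga\in S_R$. Fix $\e<\e_0$ so that conjugation by $S_R^{\pm1}$ maps the $\e$-ball into the $\e_0$-ball. Finally, fix a multiple $R'$ of $R$ for which Lemma \ref{null} holds.

Call a time $s\in R\Z\cap[0,m]$ \emph{close} if $gA(s)\in QG_\e$, and then put $v_s=v(gA(s))$. Since $g\notin Q$, we have $v_s\ne0$. We apply Lemma \ref{count} in three ways.

First, call an $R'$-block starting at $s$ bad if $s$ is not close and the shadow of the block meets $E(gA(s))$. Do this for each of the $R'/R$ translates of the grid $R'\Z$. By Lemma \ref{null} and \eqref{meet}, for $A\in\mathcal S$ outside a negligible set, at least $97\%$ of the times are close.

Second, call the $R$-block $\ga=A[s,s+R]$ bad if $s$ is close and the first inequality in \eqref{bad} holds with $v=v_s$. The vector $v_s$ depends only on the part of $A$ before the block.

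Third, call this block bad if $s+R$ is close and the second inequality holds with $v=v_{s+R}$. For $A\in\mathcal S$ we have
$$\Delta_2\,gA(s+R)=\Delta_2\,(A[s+R,m]g')^{-1},$$
so closeness of $s+R$ and the vector $v_{s+R}$ depend only on the part of $A$ after the block.

The three negligible sets obey bounds independent of $g$ and $g'$. If $\eta_0$ is small, some $A\in\mathcal S$ avoids all of them. It has a block with both ends close which is bad in neither the second nor the third sense. By \eqref{drift}, $v_{s+R}=\ga^{-1}v_s\ga$ for this block. So $\|v_{s+R}\|>\|v_s\|>\|v_{s+R}\|$, which is absurd.\qed

\section{Applications to multiplicities and correlations}\label{sec:app}

Suppose that $\ga$ has minimal word length in its conjugacy class. Then (G1) gives $\dd(\ga)=\lim_k\dd(\ga^k)/k+O(1)$. The limit is $\delta_\Ga\ell_\ga$ or $\psi_\vv(\lambda(\rho(\ga)))$, where $\lambda$ is the Jordan projection. Being accidental depends only on the two conjugacy classes. So Theorem \ref{gen} also holds for conjugacy classes ordered by these quantities.

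\subsection*{Proof of Theorem \ref{main}}
Use the gauges $\delta_{\Ga_i}\operatorname{dist}(o,\ga o)$ and $n=\delta_{\Ga_1}T+O(1)$. It remains to check that every $g\in\mathcal V$ gives a commensuration. The subgroup $g\Ga_1g^{-1}\cap\Ga_2$ of $\Ga_2$ is convex cocompact, with exponent $\delta_{\Ga_1}\ge\delta_{\Ga_2}$. A subgroup of divergence type with a smaller limit set has a strictly smaller exponent \cite{DOP}. So the two limit sets agree, and the index is finite.\qed

\subsection*{Proofs of Corollaries \ref{simple} and \ref{disjoint}}
Let $g\in\mathcal V$. On a finite index subgroup of $\Ga_1$, the map $\ga\mapsto g\ga g^{-1}\in\Ga_2$ preserves traces at $t_0$, hence at $t_1$. So it is also induced by a conjugation at $t_1$, and $g$ is the first component of an element of $Q$. By Lemma \ref{finite}, $\Ga_2\backslash\mathcal V$ is finite. In particular, a transcendental $\Ga$ has finite index in $\hat\Ga=\Comm(\Ga)$.

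Write $\delta=\delta_\Ga$. Among the loxodromic conjugacy classes of $\hat\Ga$ of length at most $T$, discard those which do not generate their centralizer, and those equal to their inverse. The former are proper powers or lie on one of finitely many elliptic axes modulo $\hat\Ga$. The latter are products of two involutions whose axes are at distance at most $T/2$. In all, we discard $O(e^{\delta T/2})$ classes.

Let $F$ be a finite quotient of $\hat\Ga$. Let $f$ be a class function on $F$ whose value at $x$ depends only on the group $\langle x\rangle$. Summing over the remaining classes,
\begin{equation}\label{cheb}
\sum_{\ell_\ga\le T}f(\ga)=\Big(\frac1{\#F}\sum_{x\in F}f(x)+o(1)\Big)\frac{e^{\delta T}}{\delta T}.
\end{equation}
For a transitive permutation character, this is \eqref{pgt} for the corresponding finite index subgroup; torsion is allowed in \cite{Rob}. By Artin's induction theorem, $f$ is a linear combination of such characters.

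Let $\chi$ be the permutation character of $\hat\Ga/\Ga$. By Theorem \ref{main}, up to an exponentially small proportion, the complex lengths of $\Ga$ correspond bijectively to the pairs $\{[\ga],[\ga^{-1}]\}$ of classes of $\hat\Ga$ with $\chi(\ga)>0$. Corollary \ref{simple} is therefore \eqref{cheb} for the indicator function of $\{\chi>0\}$.

Corollary \ref{disjoint}(1) follows from \eqref{pgt} if the two exponents differ, and from Theorem \ref{main} if they agree. In (2), the hypothesis forces the exponents to agree, and forces almost all classes of each group to have their complex length in the other spectrum. By Theorem \ref{main}, we may conjugate so that the groups have the same commensurator $\hat\Ga$. Let $\chi_i$ be the permutation character of $\hat\Ga/\Ga_i$. Apply Theorem \ref{main} to all four pairs $(\Ga_i,\Ga_j)$. For all but an exponentially small proportion of the classes of $\hat\Ga$ meeting $\Ga_1\cup\Ga_2$, we get $m_{\Ga_i}(\ell^\C_\ga)=2\chi_i(\ga)$, and different pairs $\{[\ga],[\ga^{-1}]\}$ have different complex lengths. Now \eqref{cheb} with $f=|\chi_1-\chi_2|$ gives $\chi_1=\chi_2$.\qed

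\subsection*{Proof of Theorem \ref{tubes}}
For (1), take $\Ga_1=\Ga_2=\rho_1(\Ga)$. The self-joining by $\rho$ is Zariski dense and Anosov, with growth indicator $\delta_\rho$ \cite{CO}. Use its gauge in the direction $\vv$ on both groups. On the box, $\psi_\vv\circ\lambda=\delta_\rho(\vv)T+O(1)$. By Theorem \ref{gen} and \eqref{co}, all but an exponentially small proportion of the classes in the box share their vector with at most $2[\Comm(\Ga_1):\Ga_1]$ classes. If the index is one, these classes are exactly $[\ga]$ and $[\ga^{-1}]$, which are distinct.

For (2), remove from the Hitchin component the sets
$$\{\rho:\tr\operatorname{Ad}\rho(\ga)=\tr\operatorname{Ad}\rho(\ga')\}$$
which are proper. For any remaining $\rho$, the equality $\lambda(\rho(\ga))=\lambda(\rho(\ga'))$ implies that the adjoint traces agree on the whole component. Restricting to the Fuchsian locus, we see that $\ga$ and $\ga'$ have the same length in every hyperbolic metric.

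In genus at least three, a generic surface group is a maximal discrete group of isometries of $\mathbb H^2$ (see \cite{Gre}). So we can choose a metric whose group $\Ga_1$ is transcendental and equal to its commensurator. Apply Theorem \ref{gen} with $\Ga_2=\Ga_1$ and the gauge of $\rho$ in the direction of the tube. Outside an exponentially small proportion, a class $[\ga]$ in the tube can share its Jordan projection only with $[\ga^{-1}]$. In that case $\lambda(\rho(\ga))$ lies in the proper subspace fixed by the opposition involution. Up to a bounded set, the intersection of this subspace with the tube lies in tubes whose cross-sections have arbitrarily small volume. By \cite[Theorem 4.2]{CO}, the proportion of such classes tends to zero.\qed

\end{document}
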